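\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{linial}{Linial's Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\load}{\operatorname{load}}

\begin{document}
\title{Breaking the Quadratic Barrier for Distributed Coloring in $O(\log^* n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linial [FOCS'87] showed that graphs of maximum degree $\Delta$ can be colored with $O(\Delta^2)$ colors in $O(\log^* n)$ deterministic rounds of the LOCAL model. Later algorithms use fewer colors, but the factor they save is only polynomial in the number of additional rounds. It has thus remained open whether $\Delta^2/\log\Delta$ colors can be reached in $O(\log^* n)$ rounds, and whether constantly many additional rounds can bring the number of colors down to $o(\Delta^2)$.

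We answer both questions affirmatively. Seventeen additional rounds reduce the number of colors to $\Delta^2/2^{\frac12\sqrt{\log\Delta}}$, and a total of $O(\log^* n)$ rounds suffices for $\Delta^2/2^{\omega(\sqrt{\log\Delta})}$ colors. Our book-keeping resembles that behind the sharp threshold for the distributed Lov\'asz Local Lemma, in which variables are fixed step by step and the two endpoints of each edge divide a budget between them. Linial's algorithm corresponds to dividing every budget evenly, while an uneven division seems to require that one endpoint waits for the other. We show that linear algebra can produce an uneven division on almost all edges at once, in a constant number of steps.
\end{abstract}

\section{Introduction}
\subsection{Background}

In the distributed coloring problem, the nodes of an $n$-node graph of maximum degree $\Delta$ communicate in synchronous rounds, and each node has to choose a color that differs from the colors of its neighbors. The basic result on this problem is due to Linial \cite{Lin92}.

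\begin{linial}
A proper coloring with $O(\Delta^2)$ colors can be computed deterministically in $O(\log^* n)$ rounds.
\end{linial}

The runtime is optimal, since coloring a cycle with constantly many colors takes $\Omega(\log^* n)$ rounds \cite{Lin92}. The number of colors is far above the $\Delta+1$ colors that a sequential greedy algorithm uses. This matters beyond coloring: many deterministic algorithms begin with Linial's coloring and then process the color classes one after the other.

\paragraph{Spending more rounds}
Linial asked whether the quadratic bound can be beaten in polylogarithmic time, and Barenboim and Elkin \cite{BE11} showed that it can. Another line of work studies runtimes of the form $f(\Delta)+O(\log^* n)$ \cite{SV93,KW06,BE09,Kuh09,Bar16,FHK16,BEG18,MT20,Mau21,FK26b}. Its best trade-off gives $O(\Delta^{1+\eps})$ colors in $O(\Delta^{(1-\eps)/2}+\log^* n)$ rounds \cite{Bar16,BEG18,Mau21}. In other words, $k$ additional rounds save a factor of about $k^2$. Within $O(\log^* n)$ rounds, these methods therefore save only a factor polynomial in $\log^* n$.

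\paragraph{The quadratic barrier}
There is some evidence that this is the true behavior. Hefetz, Kuhn, Maus and Steger \cite{HKMS16}, following \cite{SV93,KW06}, show that a \emph{one-round} algorithm that starts from a coloring with sufficiently many colors needs $\Omega(\Delta^2)$ colors. They also prove a polynomial trade-off between rounds and colors in a weaker model, in which a node sees the set of messages it receives but not their multiplicities. In the LOCAL model itself, the following has remained open.

\begin{question}\label{q:main}
Is Linial's bound essentially optimal for its runtime? Specifically, can an $O(\Delta^2)$-coloring be turned into an $o(\Delta^2)$-coloring in $O(1)$ rounds, and can one color with $\Delta^2/\log\Delta$ colors in $O(\log^* n)$ rounds?
\end{question}

\subsection{Contributions and Techniques}

We resolve Question~\ref{q:main} by showing that a constant number of rounds saves a factor larger than every power of $\log\Delta$. All logarithms are binary.

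\begin{theorem}\label{thm:coloring}
There is a constant $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$ and every power of two $k$ with $2\le k\le(\log\Delta)^{1/5}$. Given a proper coloring with at most $\Delta^3$ colors of a graph of maximum degree at most $\Delta$, a deterministic algorithm computes in $8k+1$ rounds a proper coloring with at most
\[
\Delta^2\big/2^{\frac12\sqrt{\log k\cdot\log\Delta}}
\]
colors. In each round, each node sends one message of $O(\log\Delta)$ bits to all of its neighbors.
\end{theorem}

For $k=2$, this gives $\Delta^2/2^{\frac12\sqrt{\log\Delta}}$ colors $17$ rounds after Linial's algorithm has finished. For $k=\Theta(\log^*\Delta)$, it gives
\[
\Delta^2\big/2^{\omega(\sqrt{\log\Delta})}\ \text{ colors in }\ O(\log^* n)\ \text{ rounds},
\]
where the constant in the runtime does not depend on $\Delta$. Our saving is still $\Delta^{o(1)}$, and we do not decide whether $\Delta^{2-\eps}$ colors can be reached in $O(\log^* n)$ rounds for a constant $\eps>0$.

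The proof applies equally to arbdefective colorings \cite{BE11}. A coloring together with an orientation of the edges is \emph{$d$-arbdefective} if each node has at most $d$ out-neighbors of its own color. For $d=\Delta/p$, Kuhn's algorithm \cite{Kuh09} achieves $O(p^2)$ colors in $O(\log^* n)$ rounds.

\begin{theorem}\label{thm:arb}
For every sufficiently large $p\le\Delta$, a $(\Delta/p)$-arbdefective coloring with at most $p^2/2^{\frac12\sqrt{\log p}}$ colors can be computed deterministically in $O(\log^* n)$ rounds.
\end{theorem}

\paragraph{Previous Techniques}
Our approach resembles the work of Brandt, Maus and Uitto \cite{BMU19} and of Brandt, Grunau and Rozho\v{n} \cite{BGR20} on the Lov\'asz Local Lemma (LLL) under the criterion $p2^d<1$. In their algorithm, each edge carries one value for each endpoint, and the two values share a fixed budget. The values at a node bound the conditional probability of its bad event. The random variables are fixed one at a time, and each can be fixed without violating these bounds because the tuples of values that cannot be afforded form a convex set. The convexity proof in \cite{BGR20} is built from a single operation, which moves a small part of the budget of an edge from one endpoint to the other.

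We also have two values per edge, a common budget, and a fixing step. In our setting the convex set is a half-space, so the fixing step is an instance of the method of conditional expectations \cite{ES73}, and we do not need the convexity theorem of \cite{BGR20}. Our difficulty lies in the operation that moves budget along an edge. The LLL algorithm can perform it freely because adjacent nodes act at different times, and this is why that algorithm takes $O(d^2+\log^* n)$ rounds. We have to perform it while all nodes act at once.

\paragraph{New Techniques}
We regard a color as a vector of $m$ bits. A node fixes its color in a few steps, and in each step it announces the values of some linear forms in these bits. We call the order in which it goes through the forms its \emph{schedule}.

Suppose that $v$ is about to fix a form whose value would be determined by the earlier announcements of $v$ and of a neighbor $u$ if the two were to end up with the same color. Then a random value separates $v$ from $u$ with probability $1/2$, whatever $u$ does afterwards. The number $a_{vu}$ of such forms is the \emph{share} of $v$ on the edge $\{u,v\}$. The two shares obey the budget
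\[
a_{vu}+a_{uv}\le m .
\]
If each edge is assigned to one of its endpoints, and $\sum_u2^{-a_{vu}}<1$ over the edges assigned to each node $v$, then the fixing process ends in a proper coloring. The even division $(m/2,m/2)$ leads to $2^m\approx\Delta^2$, which is Linial's bound. The sequential greedy algorithm realizes the division $(m,0)$ and needs $2^m\approx\Delta$.

To move away from the even division, we group the nodes into classes such that few edges lie inside a class, and we name the classes by strings of length $\ell$. We cut the color into $\ell$ blocks, one for each position of the string. Our main construction is a schedule for each class with the following property. For any two classes, the block at the first position where their names differ goes entirely to the lexicographically larger class, and every other block is divided \emph{exactly} evenly. All blocks are processed in parallel, so the number of steps does not depend on the number of classes. A block needs $\Theta(\ell)$ bits. Hence we can take $\ell=\Theta(\sqrt m)$, and we save a factor of $2^{\Theta(\sqrt m)}$.

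\subsection{Further Related Work}

Defective colorings were introduced to distributed computing by Barenboim and Elkin \cite{BE09} and by Kuhn \cite{Kuh09}. We obtain our classes from one round of Kuhn's algorithm. Making only one endpoint responsible for each edge is the idea behind arbdefective colorings \cite{BE11}. Narrowing down a set of candidate colors in several steps is also familiar, for instance from color space reduction \cite{Kuh20} and from the two-sweep algorithm \cite{BE09,FK26a}. The use of the first position at which two labels differ goes back to Cole and Vishkin \cite{CV86}. For edges inside a class we use the rank-metric codes of Delsarte \cite{Del78} and Gabidulin \cite{Gab85}, which take the place of the low-degree polynomials in Linial's algorithm.

At the other end of the trade-off, Fuchs and Kuhn \cite{FK26b} recently obtained a $(\Delta+1)$-coloring in $O(\sqrt\Delta+\log^* n)$ rounds, improving on \cite{FHK16,BEG18,MT20}. On lower bounds for vertex coloring, see also the recent preprint \cite{LB26}.

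\section{Preliminaries}
\subsection{Model}

We work in the deterministic LOCAL model \cite{Lin92,Pel00}. The input graph $G$ is also the communication network. Nodes have distinct $O(\log n)$-bit identifiers and know $n$ and $\Delta$. In a round, every node sends a message to each neighbor, receives the messages of its neighbors, and performs an arbitrary local computation. At the end, every node outputs its color.

Apart from Linial's Theorem, we use one result without proof, and only for Theorem~\ref{thm:arb}.

\begin{theorem}[\cite{Kuh09}]\label{thm:kuhn}
For every integer $0\le d\le\Delta$, a coloring with $O\big((\Delta/(d+1))^2\big)$ colors in which each node has at most $d$ neighbors of its own color can be computed deterministically in $O(\log^* n)$ rounds.
\end{theorem}

\subsection{The Reduction}\label{sec:reduction}

In this section we reduce the coloring problem to the problem of choosing good schedules. Unless stated otherwise, subspaces, dimensions and linear maps are over $\F_2$.

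Let $W$ be a vector space of dimension $m$. A \emph{color} is a linear map $W\to\F_2$, so there are $2^m$ colors. A partially fixed color is a linear map defined on a subspace of $W$.

\begin{definition}[schedules and shares]
An \emph{$R$-step schedule} on $W$ is a chain $U=(U_0,\dots,U_R)$ of subspaces with $\{0\}=U_0\subseteq U_1\subseteq\dots\subseteq U_R=W$. For two $R$-step schedules $U,U'$ and $1\le t\le R$, let
\begin{equation}\label{eq:share}
a_t(U,U')=\dim(U_t\cap U'_{t-1})-\dim(U_{t-1}\cap U'_{t-1}).
\end{equation}
The \emph{share of $U$ against $U'$} is $a(U,U')=\sum_{t=1}^Ra_t(U,U')$.
\end{definition}

Each $a_t$ is non-negative. Since $U_t\cap(U_{t-1}+U'_{t-1})=U_{t-1}+(U_t\cap U'_{t-1})$, we can also write
\begin{equation}\label{eq:share2}
a_t(U,U')=\dim\big(U_t\cap(U_{t-1}+U'_{t-1})\big)-\dim U_{t-1}.
\end{equation}
The following observation is the budget constraint mentioned in the introduction. It explains our terminology, and the proofs do not depend on it.

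\begin{observation}
Any two $R$-step schedules satisfy $a(U,U')+a(U',U)\le m$.
\end{observation}
\begin{proof}
The spaces $U_t\cap U'_{t-1}$ and $U_{t-1}\cap U'_t$ lie in $U_t\cap U'_t$ and intersect in $U_{t-1}\cap U'_{t-1}$. Hence $a_t(U,U')+a_t(U',U)\le\dim(U_t\cap U'_t)-\dim(U_{t-1}\cap U'_{t-1})$. Now sum over $t$.
\end{proof}

\begin{definition}[load]
Suppose that the edges of $G$ are oriented and that each node $v$ has an $R$-step schedule $U^v$ on $W$. Writing $N^+(v)$ for the set of out-neighbors of $v$, the \emph{load} of $v$ is
\[
\load(v)=\sum_{u\in N^+(v)}2^{-a(U^v,U^u)}.
\]
\end{definition}

\begin{lemma}\label{lem:fixing}
Suppose that each node knows its own schedule, its out-neighbors, and their schedules. Then in $R-1$ rounds the nodes can choose colors such that each node $v$ has at most $\load(v)$ out-neighbors of its own color. In each round, each node sends one message of at most $m$ bits to all of its neighbors.
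\end{lemma}
\begin{proof}
The algorithm has $R$ steps. After step $t$, node $v$ holds a linear map $\phi_v^t:U_t^v\to\F_2$ that extends $\phi_v^{t-1}$, where $\phi_v^0$ is the map on $\{0\}$. Between two steps, each node sends its current map to its neighbors, as the list of its values on a canonical basis. We call two maps \emph{compatible} if they agree on the intersection of their domains.

For $u\in N^+(v)$ and $0\le t\le R$, let $\rho_{vu}^t=\prod_{t'>t}2^{-a_{t'}(U^v,U^u)}$. The book-keeping value of $v$ on this edge after step $t$ is
\[
b_{vu}^t=\begin{cases}\rho_{vu}^t&\text{if $\phi_v^t$ and $\phi_u^t$ are compatible,}\\0&\text{otherwise.}\end{cases}
\]
We maintain, for each node $v$, the invariant
\begin{equation}\label{eq:invariant}
\sum_{u\in N^+(v)}b_{vu}^t\le\load(v).
\end{equation}
For $t=0$ it holds with equality.

Consider step $t$ at node $v$. For a linear extension $\psi$ of $\phi_v^{t-1}$ to $U_t^v$ and for $u\in N^+(v)$, let $b_u(\psi)=\rho_{vu}^t$ if $\psi$ is compatible with $\phi_u^{t-1}$, and let $b_u(\psi)=0$ otherwise. Node $v$ can compute these numbers. We claim that for a uniformly random extension $\psi$,
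\begin{equation}\label{eq:mean}
\mathbb E[b_u(\psi)]=b_{vu}^{t-1}.
\end{equation}
If $\phi_v^{t-1}$ and $\phi_u^{t-1}$ are incompatible, both sides vanish. Otherwise, extend a basis of $U_{t-1}^v\cap U_{t-1}^u$ to a basis of $U_t^v\cap U_{t-1}^u$. This adds $a_t(U^v,U^u)$ vectors, and $\psi$ is compatible with $\phi_u^{t-1}$ exactly if the two maps agree on them. The added vectors are linearly independent modulo $U_{t-1}^v$, because a combination of them that lies in $U_{t-1}^v$ lies in $U_{t-1}^v\cap U_{t-1}^u$. So the values of $\psi$ on them are independent uniform bits, and $\psi$ is compatible with $\phi_u^{t-1}$ with probability $2^{-a_t(U^v,U^u)}$. This proves \eqref{eq:mean}.

The tuples in $\mathbb R^{N^+(v)}$ whose sum exceeds $\load(v)$ form a convex set. By \eqref{eq:mean} and the invariant for $t-1$, the average of the tuples $(b_u(\psi))_{u}$ lies outside this set, so one of these tuples does too. Node $v$ takes the first such $\psi$ as $\phi_v^t$. Its neighbors extend their maps at the same time, but extending a map cannot remove an incompatibility. Hence $b_{vu}^t\le b_u(\phi_v^t)$ for all $u\in N^+(v)$, and \eqref{eq:invariant} holds for $t$.

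After step $R$, all maps are colors and $\rho_{vu}^R=1$. The left side of \eqref{eq:invariant} is then the number of out-neighbors that have the same color as $v$.
\end{proof}

It remains to find schedules with small loads in a space of small dimension. This is our main technical result.

\begin{theorem}\label{thm:main}
There is a constant $p_0$ such that the following holds for all $p\ge p_0$ and every power of two $k$ with $2\le k\le(\log p)^{1/5}$. Let $G$ be a graph of maximum degree at most $\Delta$ with a given proper coloring with at most $p^3$ colors. In two rounds, the nodes can compute an orientation of $G$ and $8k$-step schedules on a common space of dimension
\[
m\le2\log p-\tfrac12\sqrt{\log k\cdot\log p}
\]
such that $\load(v)\le\Delta/(2p)$ for every node $v$. Each node learns the orientation of its edges and the schedules of its neighbors. In both rounds, each node sends one message of $O(\log p)$ bits to all of its neighbors.
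\end{theorem}

Both theorems of the introduction follow.

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Apply Theorem~\ref{thm:main} with $p=\Delta$, and then Lemma~\ref{lem:fixing}. This takes $2+(8k-1)$ rounds and uses $2^m$ colors. All loads are at most $1/2$, so no node has an out-neighbor of its own color. As every edge is oriented, the coloring is proper.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arb}]
Theorem~\ref{thm:kuhn} with $d=\lfloor\Delta/(2p)\rfloor$ gives a coloring with $O(p^2)\le p^3$ colors. Orient its monochromatic edges by identifiers. On the graph of the remaining edges the coloring is proper, and there we apply Theorem~\ref{thm:main} with $k=2$, followed by Lemma~\ref{lem:fixing}. In the resulting coloring, each of the two kinds of edges gives a node at most $\Delta/(2p)$ out-neighbors of its own color.
\end{proof}

\section{Proving that the loads can be made small}

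In this section we derive Theorem~\ref{thm:main} from two lemmas, whose proofs follow in Sections~\ref{sec:technical} and~\ref{sec:construction}.

\subsection{Notation}\label{sec:notation}

Let $L=\log p$ and $\kappa=\log k$. We call the given colors \emph{input colors} and write them as strings of $B=\lceil3L\rceil$ bits. Let $\ell$ be the largest multiple of $k$ that is at most $\frac23\sqrt{L/\kappa}$, and set
\begin{align*}
w&=\kappa\ell, & s&=\big\lfloor\tfrac12\big(w-k\log(\ell+1)\big)\big\rfloor,\\
D&=15k, & m&=2\big(\lceil L+\log B\rceil-s+(4k+1)D+2\big),\\
h&=\ell w/(2k), & g&=m/2-2\ell w .
\end{align*}
All of these are integers; for $h$, note that $k$ divides $\ell$ and that $w$ is even.

A \emph{class} is a string $x\in\{0,\dots,k-1\}^\ell$ in which each of the $k$ digits occurs exactly $\ell/k$ times. Classes are ordered lexicographically.

\begin{observation}\label{obs:parameters}
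If $p_0$ is large enough, then
\begin{enumerate}
\item[(i)] $1\le s\le w$, and there are at least $2^{2s}$ classes;
\item[(ii)] $h(D+1)\ge B$ and $g(D+1)\ge B$;
\item[(iii)] $m\le2L-\frac12\sqrt{\kappa L}$.
\end{enumerate}
\end{observation}
\begin{proof}
The following estimates hold for $L\to\infty$, uniformly in $2\le k\le L^{1/5}$. We have $k=o(\sqrt{L/\kappa})$, so $\frac25L\le\ell w\le\frac49L$. Moreover, $w$ and $2s$ are both $\frac23\sqrt{\kappa L}-O(k\log L)$. In particular $1\le s\le w$ and $s=o(L)$.

For (i), sort the $k^\ell=2^w$ strings by how often each digit occurs. There are at most $(\ell+1)^k$ groups, and the group with equal frequencies is a largest one. So there are at least $2^w/(\ell+1)^k\ge2^{2s}$ classes.

For (ii), we have $h\ge L/(5k)$ and $g\ge L-s-\frac89L\ge L/10\ge L/(5k)$. Multiplying $L/(5k)$ by $D+1$ gives $3L+L/(5k)\ge B$.

For (iii), we have $m=2L-2s+O(k^2+\log L)=2L-\frac23\sqrt{\kappa L}+O(L^{2/5})$, and the error term is eventually smaller than $\frac16\sqrt L$.
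\end{proof}

\subsection{Proof}

The first lemma assigns classes so that few edges lie inside a class. It is one round of Kuhn's algorithm \cite{Kuh09}, and we include the short proof in Section~\ref{sec:technical}.

\begin{lemma}\label{lem:classes}
Once it knows the input colors of its neighbors, each node can choose a class such that at most $\Delta B2^{-s}$ of its neighbors choose the same class.
\end{lemma}

The second lemma is the core of the paper. It gives the larger of two classes more than half of the budget, and it loses little inside a class. We prove it in Section~\ref{sec:construction}.

\begin{lemma}\label{lem:schedules}
There are $8k$-step schedules $U^{x,\gamma}$ on a common space of dimension $m$, one for each class $x$ and each input color $\gamma$, such that for all $\gamma\ne\gamma'$,
\begin{enumerate}
\item[(i)] $a(U^{x,\gamma},U^{y,\gamma'})\ge m/2+2w-D$ for all classes $x>y$, and
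\item[(ii)] $a(U^{x,\gamma},U^{x,\gamma'})\ge m/2-(4k+1)D$ for every class $x$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In the first round the nodes exchange their input colors and choose classes by Lemma~\ref{lem:classes}. In the second round they exchange their classes. A node with class $x$ and input color $\gamma$ uses the schedule $U^{x,\gamma}$. The family of schedules depends only on $p$ and $k$, so each node knows the schedules of its neighbors.

An edge between different classes is oriented from the larger class to the smaller. An edge inside a class is oriented from the larger input color to the smaller. Adjacent nodes have different input colors, so Lemma~\ref{lem:schedules} applies to every edge. Using $s\le w$ and then the definition of $m$, we get
\begin{align*}
\load(v)&\le\Delta\cdot2^{-m/2-2w+D}+\Delta B2^{-s}\cdot2^{-m/2+(4k+1)D}\\
&\le2\Delta B\cdot2^{-s+(4k+1)D-m/2}
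\le\frac{2\Delta B}{4pB}=\frac{\Delta}{2p}.
\end{align*}
The bound on $m$ is Observation~\ref{obs:parameters}(iii).
\end{proof}

\section{Technical preparation}\label{sec:technical}

We first prove the lemma on classes, and then collect three tools for building schedules.

\begin{proof}[Proof of Lemma~\ref{lem:classes}]
Let $Q_v$ be the polynomial over $\F_{2^s}$ of degree less than $B$ whose coefficients are the bits of the input color of $v$. For each neighbor $u$, the polynomial $Q_u-Q_v$ is non-zero and has fewer than $B$ roots. By averaging, there is a point $z_v\in\F_{2^s}$ such that at most $\Delta B2^{-s}$ neighbors $u$ satisfy $Q_u(z_v)=Q_v(z_v)$.

By Observation~\ref{obs:parameters}(i), we can fix an injection from $\F_{2^s}^2$ into the set of classes. Node $v$ chooses the image of $(z_v,Q_v(z_v))$. A neighbor $u$ with the same class has $z_u=z_v$ and $Q_u(z_v)=Q_v(z_v)$, so it is among the neighbors counted above.
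\end{proof}

The first tool says that schedules can be run in parallel. The \emph{direct sum} of $R$-step schedules $U$ on $W$ and $X$ on $W'$ is the schedule $U\oplus X=(U_t\oplus X_t)_t$ on $W\oplus W'$.

\begin{observation}\label{obs:sum}
We have $a(U\oplus X,U'\oplus X')=a(U,U')+a(X,X')$.
\end{observation}
\begin{proof}
Both intersections in \eqref{eq:share} split along the direct sum.
\end{proof}

The second tool says that intermediate steps do no harm. A \emph{refinement} of an $R$-step schedule $U$ is a $2R$-step schedule $\widehat U$ with $\widehat U_{2t}=U_t$ for all $t$.

\begin{lemma}\label{lem:refine}
If $\widehat U$ and $\widehat U'$ are refinements of $U$ and $U'$, then $a(\widehat U,\widehat U')\ge a(U,U')$.
\end{lemma}
\begin{proof}
Fix $t$, and let $M=\widehat U_{2t-1}$ and $M'=\widehat U'_{2t-1}$. Since $U'_{t-1}\subseteq M'$, there is a natural map from $U_t\cap U'_{t-1}$ to $(U_t\cap M')/(M\cap M')$, and its kernel is $M\cap U'_{t-1}$. Therefore
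\[
a_{2t}(\widehat U,\widehat U')\ge\dim(U_t\cap U'_{t-1})-\dim(M\cap U'_{t-1}).
\]
By definition,
\[
a_{2t-1}(\widehat U,\widehat U')=\dim(M\cap U'_{t-1})-\dim(U_{t-1}\cap U'_{t-1}).
\]
The two right sides add up to $a_t(U,U')$.
\end{proof}

The third tool is a large family of subspaces of half the dimension, any two of which are almost complementary. These are the graphs of the codewords of a Delsarte--Gabidulin code \cite{Del78,Gab85}.

\begin{lemma}\label{lem:code}
Let $Z$ be a space of dimension $2r$, where $r(D+1)\ge B$. There are $r$-dimensional subspaces $\Gamma_\gamma(Z)$ of $Z$, one for each input color $\gamma$, such that
\[
\dim\big(\Gamma_\gamma(Z)+\Gamma_{\gamma'}(Z)\big)\ge2r-D\qquad\text{for all }\gamma\ne\gamma'.
\]
\end{lemma}
\begin{proof}
Identify $Z$ with $\F_{2^r}^2$. Since $2^{r(D+1)}\ge2^B$, we can assign to the input colors distinct polynomials of the form $P_\gamma(z)=\sum_{j=0}^Dc_jz^{2^j}$ with coefficients in $\F_{2^r}$. Each of them defines an $\F_2$-linear map, so
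\[
\Gamma_\gamma(Z)=\{(z,P_\gamma(z)):z\in\F_{2^r}\}
\]
is a subspace of dimension $r$. For $\gamma\ne\gamma'$, the non-zero polynomial $P_\gamma-P_{\gamma'}$ has at most $2^D$ roots. Hence the two subspaces intersect in dimension at most $D$.
\end{proof}

\section{Construction of schedules}\label{sec:construction}

This section proves Lemma~\ref{lem:schedules}. We explain the idea for binary digits before giving the construction for all $k$.

\subsection{Informal outline for $k=2$}

Let $F$ be a finite field, and count shares in dimensions over $F$. Consider the plane $F^2$. A node has a \emph{slope} $\sigma\in F$ and a \emph{delay}, which is $0$ or $1$. With delay $0$, it fixes its color on the line spanned by $(1,\sigma)$ in step $1$ and on the whole plane in step $3$. With delay $1$, it does the same in steps $2$ and $4$. For two nodes there are three possibilities.

\begin{itemize}
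\item The slopes differ. Then the two lines span the plane, and each node gets share $1$, \emph{regardless of the delays}.
\item The slopes agree and the delays differ. Then the delayed node gets share $2$ and the other gets $0$.
\item The slopes and the delays agree. Then both nodes get $0$.
\end{itemize}

\paragraph{Moving budget in one block}
The slopes thus decide whether the delays have any effect. We use one plane for each position $i$ of the class $x$, with the prefix $x_1\dots x_{i-1}$ as the slope and the digit $x_i$ as the delay. Suppose that $x>y$ and that the two strings first differ at position $j$. In plane $j$ the slopes agree and $x$ is delayed, so $x$ gets the whole plane. In the planes $i>j$ the slopes differ. These planes are divided evenly, and so the later digits cannot cancel the advantage of $x$.

\paragraph{Avoiding waste in the other blocks}
In the planes $i<j$ the two nodes behave identically, and the budget of these planes is lost. To recover it, we replace each of the two dimensions by a plane of its own, which the node fixes in two consecutive steps with its \emph{entire} class as the slope. These inner slopes differ for any two classes. A block now has dimension $4$, and the shares are as follows.
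\[
\begin{array}{l|ccc}
&i<j&i=j&i>j\\\hline
\text{share of }x&2&4&2\\
\text{share of }y&2&0&2
\end{array}
\]
The field must have $2^\ell$ elements, so the blocks take $4\ell^2$ bits in total. A color has about $2\log\Delta$ bits, which allows $\ell=\Theta(\sqrt{\log\Delta})$.

Two nodes of the same class still behave identically. For them we split every step once more, using the input color and Lemma~\ref{lem:code}, which restores an almost even division. Only about a $2^{-\ell/2}$ fraction of the $\Delta$ edges at a node are of this kind. They therefore require about $(2^{-\ell/2}\Delta)^2=\Delta^2/2^\ell$ colors.

\subsection{Construction of schedules for all $k$}

Let $F=\F_{2^w}$. As $2^w=k^\ell$, we can fix a bijection $\iota:\{0,\dots,k-1\}^\ell\to F$. For a class $x$ and a position $1\le i\le\ell$, define two bases of $F^2$ by
\begin{align*}
\alpha_0^{x,i}&=\big(1,\iota(x_1,\dots,x_{i-1},0,\dots,0)\big), & \alpha_1^{x,i}&=(0,1),\\
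\beta_0^{x}&=\big(1,\iota(x)\big), & \beta_1^{x}&=(0,1).
\end{align*}
The four vectors $\alpha_e^{x,i}\otimes\beta_f^x$ with $e,f\in\{0,1\}$ form an $F$-basis of $F^2\otimes_FF^2$. This space has dimension $4w$ over $\F_2$.

\begin{definition}[class schedules]
We say that the vector $\alpha_e^{x,i}\otimes\beta_f^x$ \emph{enters} at step
\[
2ke+2x_i+f+1\in\{1,\dots,4k\}.
\]
The \emph{block schedule} $X^{x,i}$ is the $4k$-step schedule on $F^2\otimes_FF^2$ in which $X_t^{x,i}$ is the $F$-span of those of the four vectors that have entered by step $t$. The \emph{class schedule} of $x$ is $X^x=X^{x,1}\oplus\dots\oplus X^{x,\ell}$. It is a schedule on a space of dimension $4\ell w$.
\end{definition}

The next lemma moves $2w$ bits of the budget to the larger class.

\begin{lemma}\label{lem:transfer}
For all classes $x>y$, we have $a(X^x,X^y)\ge2\ell w+2w$.
\end{lemma}
\begin{proof}
Fix a position $i$. Call one of the four vectors of $x$ in block $i$ \emph{covered} if it lies in $X_{t-1}^{x,i}+X_{t-1}^{y,i}$, where $t$ is the step at which it enters. This sum is an $F$-subspace, so in that case it contains $X_t^{x,i}$, and \eqref{eq:share2} gives $a_t(X^{x,i},X^{y,i})=w$. The four vectors enter at different steps, so each covered vector contributes $w$ to the share in block $i$.

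Let $j$ be the first position at which $x$ and $y$ differ, so that $x_j>y_j$. For $i\le j$ we have $\alpha_e^{x,i}=\alpha_e^{y,i}$ for both values of $e$, and we write $\alpha_e$ for this vector.

\emph{Case $i<j$.} Here $x_i=y_i$. For each $e$, the vectors $\alpha_e\otimes\beta_0^x$ and $\alpha_e\otimes\beta_0^y$ enter their respective schedules one step before $\alpha_e\otimes\beta_1^x$ does. Since $\iota(x)\ne\iota(y)$, they span $\alpha_e\otimes F^2$ over $F$. Hence $\alpha_e\otimes\beta_1^x$ is covered. This gives two covered vectors.

\emph{Case $i=j$.} For each $e$, the vectors $\alpha_e\otimes\beta_0^y$ and $\alpha_e\otimes\beta_1^y$ span $\alpha_e\otimes F^2$, and both have entered the schedule of $y$ by step $2ke+2y_j+2\le2ke+2x_j$. The vectors $\alpha_e\otimes\beta_0^x$ and $\alpha_e\otimes\beta_1^x$ enter after step $2ke+2x_j$. So all four vectors are covered.

\emph{Case $i>j$.} The prefixes of length $i-1$ differ, so $\alpha_0^{x,i}$ and $\alpha_0^{y,i}$ form a basis of $F^2$. Hence
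\[
X_{2k}^{x,i}+X_{2k}^{y,i}=\big(\alpha_0^{x,i}\otimes F^2\big)+\big(\alpha_0^{y,i}\otimes F^2\big)
\]
is the whole block. The two vectors of $x$ with $e=1$ enter after step $2k$ and are therefore covered.

In total, at least $2(\ell-1)+4$ vectors are covered. The lemma follows from Observation~\ref{obs:sum}.
\end{proof}

It remains to treat two nodes of the same class, and to pad the dimension to $m$.

\begin{proof}[Proof of Lemma~\ref{lem:schedules}]
Each $t\in\{1,\dots,4k\}$ has a unique representation $t=2ke+2c+f+1$ with $e,f\in\{0,1\}$ and $0\le c<k$. At step $t$ of $X^x$, one vector enters in each block $i$ with $x_i=c$, and none enters in the other blocks. A class has $\ell/k$ such positions, so
\[
\dim X_t^x-\dim X_{t-1}^x=\ell w/k=2h.
\]
For each class $x$ and each step $t$, fix a complement $Z_{x,t}$ of $X_{t-1}^x$ in $X_t^x$. Also fix a new space $Z$ of dimension $2g$. By Observation~\ref{obs:parameters}(ii), Lemma~\ref{lem:code} applies to all of these spaces.

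For an input color $\gamma$, let $\widehat X^{x,\gamma}$ be the refinement of $X^x$ given by
\[
\widehat X_{2t-1}^{x,\gamma}=X_{t-1}^x\oplus\Gamma_\gamma(Z_{x,t}),\qquad\widehat X_{2t}^{x,\gamma}=X_t^x .
\]
Let $Y^\gamma$ be the $8k$-step schedule $(\{0\},\Gamma_\gamma(Z),Z,\dots,Z)$ on $Z$. We define
\[
U^{x,\gamma}=\widehat X^{x,\gamma}\oplus Y^\gamma .
\]
This is an $8k$-step schedule on a space of dimension $4\ell w+2g=m$.

Let $\gamma\ne\gamma'$. By \eqref{eq:share2} and Lemma~\ref{lem:code},
\begin{equation}\label{eq:pad}
a(Y^\gamma,Y^{\gamma'})\ge a_2(Y^\gamma,Y^{\gamma'})=\dim\big(\Gamma_\gamma(Z)+\Gamma_{\gamma'}(Z)\big)-g\ge g-D .
\end{equation}

For (i), let $x>y$. Lemmas~\ref{lem:refine} and~\ref{lem:transfer} give $a(\widehat X^{x,\gamma},\widehat X^{y,\gamma'})\ge2\ell w+2w$. With \eqref{eq:pad} and Observation~\ref{obs:sum}, we obtain
\[
a(U^{x,\gamma},U^{y,\gamma'})\ge2\ell w+2w+g-D=m/2+2w-D.
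\]

For (ii), fix $1\le t\le4k$. The space
\[
\widehat X_{2t-1}^{x,\gamma}+\widehat X_{2t-1}^{x,\gamma'}=X_{t-1}^x\oplus\big(\Gamma_\gamma(Z_{x,t})+\Gamma_{\gamma'}(Z_{x,t})\big)
\]
is contained in $\widehat X_{2t}^{x,\gamma}$. By Lemma~\ref{lem:code}, its dimension exceeds that of $\widehat X_{2t-1}^{x,\gamma}$ by at least $h-D$. So \eqref{eq:share2} gives $a_{2t}(\widehat X^{x,\gamma},\widehat X^{x,\gamma'})\ge h-D$. Summing over $t$, adding \eqref{eq:pad}, and using $4kh=2\ell w$, we conclude that
\[
a(U^{x,\gamma},U^{x,\gamma'})\ge4k(h-D)+g-D=m/2-(4k+1)D.\qedhere
\]
\end{proof}

\begin{thebibliography}{HKMS16}

\bibitem[Bar16]{Bar16}
Leonid Barenboim.
\newblock Deterministic $(\Delta+1)$-coloring in sublinear (in $\Delta$) time in static, dynamic, and faulty networks.
\newblock {\em Journal of the ACM}, 63(5), 2016.

\bibitem[BE09]{BE09}
Leonid Barenboim and Michael Elkin.
\newblock Distributed $(\Delta+1)$-coloring in linear (in $\Delta$) time.
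\newblock In {\em Proceedings of STOC}, 2009.

\bibitem[BE11]{BE11}
Leonid Barenboim and Michael Elkin.
\newblock Deterministic distributed vertex coloring in polylogarithmic time.
\newblock {\em Journal of the ACM}, 58(5), 2011.

\bibitem[BEG18]{BEG18}
Leonid Barenboim, Michael Elkin, and Uri Goldenberg.
\newblock Locally-iterative distributed $(\Delta+1)$-coloring below Szegedy--Vishwanathan barrier, and applications to self-stabilization and to restricted-bandwidth models.
\newblock In {\em Proceedings of PODC}, 2018.

\bibitem[BGR20]{BGR20}
Sebastian Brandt, Christoph Grunau, and V\'aclav Rozho\v{n}.
\newblock Generalizing the sharp threshold phenomenon for the distributed complexity of the Lov\'asz Local Lemma.
\newblock In {\em Proceedings of PODC}, 2020. arXiv:2006.04625.

\bibitem[BMU19]{BMU19}
Sebastian Brandt, Yannic Maus, and Jara Uitto.
\newblock A sharp threshold phenomenon for the distributed complexity of the Lov\'asz Local Lemma.
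\newblock In {\em Proceedings of PODC}, 2019.

\bibitem[CV86]{CV86}
Richard Cole and Uzi Vishkin.
\newblock Deterministic coin tossing with applications to optimal parallel list ranking.
\newblock {\em Information and Control}, 70(1):32--53, 1986.

\bibitem[Del78]{Del78}
Philippe Delsarte.
\newblock Bilinear forms over a finite field, with applications to coding theory.
\newblock {\em Journal of Combinatorial Theory, Series A}, 25(3):226--241, 1978.

\bibitem[ES73]{ES73}
Paul Erd\H{o}s and John L. Selfridge.
\newblock On a combinatorial game.
\newblock {\em Journal of Combinatorial Theory, Series A}, 14(3):298--301, 1973.

\bibitem[FHK16]{FHK16}
Pierre Fraigniaud, Marc Heinrich, and Adrian Kosowski.
\newblock Local conflict coloring.
\newblock In {\em Proceedings of FOCS}, 2016.

\bibitem[FK26a]{FK26a}
Marc Fuchs and Fabian Kuhn.
\newblock Greedy-like defective coloring: Distributed algorithms and applications.
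\newblock arXiv:2608.02386, 2026.

\bibitem[FK26b]{FK26b}
Marc Fuchs and Fabian Kuhn.
\newblock Distributed $(\Delta+1)$-coloring in $O(\sqrt\Delta+\log^* n)$ rounds.
\newblock arXiv:2610.16575, 2026.

\bibitem[Gab85]{Gab85}
Ernst M. Gabidulin.
\newblock Theory of codes with maximum rank distance.
\newblock {\em Problems of Information Transmission}, 21(1):1--12, 1985.

\bibitem[HKMS16]{HKMS16}
Dan Hefetz, Fabian Kuhn, Yannic Maus, and Angelika Steger.
\newblock Polynomial lower bound for distributed graph coloring in a weak LOCAL model.
\newblock In {\em Proceedings of DISC}, 2016. arXiv:1607.05212.

\bibitem[Kuh09]{Kuh09}
Fabian Kuhn.
\newblock Weak graph colorings: Distributed algorithms and applications.
\newblock In {\em Proceedings of SPAA}, 2009.

\bibitem[Kuh20]{Kuh20}
Fabian Kuhn.
\newblock Faster deterministic distributed coloring through recursive list coloring.
\newblock In {\em Proceedings of SODA}, 2020.

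\bibitem[KW06]{KW06}
Fabian Kuhn and Roger Wattenhofer.
\newblock On the complexity of distributed graph coloring.
\newblock In {\em Proceedings of PODC}, 2006.

\bibitem[LB26]{LB26}
A lower bound for distributed vertex coloring.
\newblock Preprint, arXiv:2612.21181, 2026.

\bibitem[Lin92]{Lin92}
Nathan Linial.
\newblock Locality in distributed graph algorithms.
\newblock {\em SIAM Journal on Computing}, 21(1):193--201, 1992. Preliminary version in FOCS 1987.

\bibitem[Mau21]{Mau21}
Yannic Maus.
\newblock Distributed graph coloring made easy.
\newblock In {\em Proceedings of SPAA}, 2021.

\bibitem[MT20]{MT20}
Yannic Maus and Tigran Tonoyan.
\newblock Local conflict coloring revisited: Linial for lists.
\newblock In {\em Proceedings of DISC}, 2020. arXiv:2007.15251.

\bibitem[Pel00]{Pel00}
David Peleg.
\newblock {\em Distributed Computing: A Locality-Sensitive Approach}.
\newblock SIAM, 2000.

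\bibitem[SV93]{SV93}
M\'ari\'o Szegedy and Sundar Vishwanathan.
\newblock Locality based graph coloring.
\newblock In {\em Proceedings of STOC}, 1993.

\end{thebibliography}
\end{document}
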